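# Lengths of saddle connections for random quadratic differentials on a fixed Riemann surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the short saddle connections of a random unit-area quadratic differential of large genus $g$ are asymptotically Poisson distributed, with mean $18\pi(b^2-a^2)$ for lengths in $[a/g,b/g]$. This answers a question of Masur, Rafi and Randecker. Moreover, no average over moduli space is needed: the same law holds on prescribed Riemann surfaces, for instance on any sequence whose systole tends to infinity. The reason is that random quadratic differentials have a universal local limit, which is a Möbius-invariant random differential on the disc. We also deduce that the Masur–Veech and Weil–Petersson measures on moduli space agree up to a subexponential factor outside a set of vanishing measure.

## 1. Introduction

We study the flat geometry of a random quadratic differential of large genus. Such a differential consists of a Riemann surface and a cotangent vector to moduli space at that surface. We show that choosing only the cotangent vector at random already produces the local statistics of the Masur–Veech measure.

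Let $\mathcal Q_g$ be the space of unit-area holomorphic quadratic differentials of genus $g$, with its Masur–Veech probability measure. Let $N_{g,[a,b]}(q)$ be the number of unoriented saddle connections of $q$ with length in $[a/g,b/g]$. For abelian differentials, Masur–Rafi–Randecker [MRR] proved that these counts are asymptotically Poisson, and they asked for an analogue on $\mathcal Q_g$.

**Theorem 1.1.** *Let $[a_1,b_1],\dots,[a_k,b_k]\subseteq[0,\infty)$ be disjoint. As $g\to\infty$, the variables $N_{g,[a_i,b_i]}$ on $\mathcal Q_g$ converge jointly in distribution to independent Poisson variables with means*
$$\lambda_{[a_i,b_i]}=18\pi\,(b_i^2-a_i^2).$$

### A fixed Riemann surface

Let $Q(X)$ be the space of holomorphic quadratic differentials on a closed Riemann surface $X$, with the area norm $\|q\|_1=\int_X|q|$. A *uniform differential on $X$* is a uniformly distributed point of the unit ball of $Q(X)$, rescaled to area $1$.

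Call a sequence $X_g$ of closed hyperbolic surfaces of genus $g\to\infty$ *tame* if the systoles are bounded below and, for each $R$, the set of points of injectivity radius less than $R$ has area $o(g)$. Every sequence with systole tending to infinity is tame. An example is given by the principal congruence covers of a compact arithmetic surface. Our main result is the following.

**Theorem 1.2.** *For every tame sequence $X_g$, the conclusion of Theorem 1.1 holds for a uniform differential on $X_g$, with the same means.*

Behind it is a local limit theorem.

**Theorem 1.3.** *There is a random holomorphic quadratic differential $q^{\mathbb D}$ on the unit disc with the following properties. Its law is Möbius-invariant, and its flat metric is almost surely complete. For any tame sequence $X_g$, scale a uniform differential on $X_g$ to area $6g$ and lift it to the universal cover, centred at a point chosen by hyperbolic area. Then the lift converges in distribution to $q^{\mathbb D}$, for the topology of locally uniform convergence. The same holds for a Masur–Veech random element of $\mathcal Q_g$.*

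The method also compares the two standard probability measures on the moduli space $\mathcal M_g$. These are the projection $\mathbb P_{\rm MV}$ of the Masur–Veech measure and the normalized Weil–Petersson volume $\mathbb P_{\rm WP}$.

**Theorem 1.4.**

*(a) There is a universal constant $c_*$ such that, along every tame sequence, the Weil–Petersson volume of the unit ball $\{\|q\|_1\le1\}\subseteq Q(X_g)$ is $e^{(c_*+o(1))g}/(6g-6)!$.*

*(b) There are subsets of $\mathcal M_g$, of measure tending to $1$ for both measures, on which $d\mathbb P_{\rm MV}/d\mathbb P_{\rm WP}=e^{o(g)}$ uniformly.*

### History and tools

The model for Theorem 1.1 is the Poisson law of Mirzakhani–Petri [MP] for random hyperbolic surfaces. Its abelian counterpart [MRR] has been extended to holonomy vectors by Fu–Sanchez [FS] and to clusters of zeros by Cao–Martinez de la Rosa [CM]. Bowen–Rafi–Vallejos [BRV] found the local limit of random translation surfaces. For quadratic differentials, Rafi–Zorich [RZ] proved Poisson laws on spheres with one zero and many poles. All of these results average over a whole stratum.

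The proof in [MRR] collapses saddle connections and compares volumes of strata. For quadratic differentials the collapse is not local, and it leads to strata with double zeros. The volume asymptotics conjectured in [ADGZZ] are known for principal strata [Agg] and for strata with only odd orders [KdV], which does not cover this case. We use neither collapsing nor volume asymptotics for these strata.

Our main tool is a Schwarz lemma for the probability measure $e^{-\|q\|_1}dq$ on $Q(X)$. We prove it by writing this measure as a mixture of Gaussians and applying the FKG inequality to the mixing variables. That device is known. It was used for product measures by Eskenazis–Nayar–Tkocz [ENT] and for gradient fields by Sellke [Sel], and Lemma 3.1 is a variant of Sellke's inequality. The new point is to combine it with the conformal invariance of $\|q\|_1$. The surgery in Section 9 is a relative of the parallelogram construction of Masur–Zorich [MZo].

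### Further questions and remarks

We do not treat the other half of the question in [MRR], which concerns closed geodesics at scale $1/\sqrt g$. Our results also suggest two further questions.

**Question 1.5.** *Are $\mathbb P_{\rm MV}$ and $\mathbb P_{\rm WP}$ mutually contiguous?*

**Question 1.6.** *Is the flat metric of $q^{\mathbb D}$ the half-translation version of the Poisson plane of [BRV]?*

Proposition 9.2 is a first step towards the second question.

### Outline of the paper

Section 2 collects background, and Section 3 proves the comparison inequality. We construct $q^{\mathbb D}$ in Section 4 and prove convergence to it in Section 5. Sections 6 and 7 give Theorem 1.2 up to the value of a universal constant. In Section 8 we pass to the whole moduli space, and in Section 9 we compute the constant.

## 2. Quadratic differentials and their measures

Let $\sigma$ be the hyperbolic area form, so that $\sigma=4(1-|z|^2)^{-2}$ on $\mathbb D$. Put $|q|_\sigma=|q|/\sigma$ and $\|q\|_2^2=\int|q|^2/\sigma$. Distances and balls $B(x,R)$ are hyperbolic unless they are called flat.

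The space $Q(X)$ has complex dimension $d=3g-3$. Let $dq$ be the Lebesgue measure given by the Weil–Petersson norm $\|\cdot\|_2$. For $t\ge0$ define
$$V_t(q)=\|q\|_1+t\|q\|_2^2,\qquad Z_t(X)=\int_{Q(X)}e^{-V_t(q)}\,dq .$$
A *sample* of a function $V$ on a vector space is a random vector with density proportional to $e^{-V}$. If $q$ is a sample of $V_0$, then $q/\|q\|_1$ is a uniform differential. The area $\|q\|_1$ is an independent Gamma variable of parameter $6g-6$, so $\|q\|_1/6g\to1$ in probability. We work with this normalization throughout.

For $x\in X$, choose measurably a universal covering $\mathbb D\to X$ sending $0$ to $x$. Write the lift of $q$ as
$$q^x=(q_0+q_1z+q_2z^2+\cdots)\,dz^2,$$
and put $j_xq=(q_0,q_1,q_2)$. For an integrable differential $\varphi$ on $\mathbb D$, its Poincaré series $\Theta\varphi\in Q(X)$ satisfies $\|\Theta\varphi\|_1\le\|\varphi\|_1$. As the injectivity radius $\operatorname{inj}(x)$ tends to infinity, $(\Theta\varphi)^x\to\varphi$ locally uniformly. The $L^2$ product of $q$ with $\Theta(z^jdz^2)$ is a fixed nonzero multiple of $q_j$.

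We use the following known results.

1. Lebesgue measure $\mu$ in period coordinates is a constant multiple of the symplectic volume of $T^*\mathcal M_g$ [DGZZ, §2.1]. Normalize $e^{-\|q\|_1}\mu$ to a probability measure $\mathbb P_g$. Then $q/\|q\|_1$ has the Masur–Veech law. Given $X$, the differential $q$ is a sample of $V_0$. The law $\mathbb P_{\rm MV}$ of $X$ is proportional to $Z_0(X)\,\mathbb P_{\rm WP}$.

2. The area Siegel–Veech constant of $\mathcal Q_g$ tends to $1/4$ [Agg]. By the Siegel–Veech formula [Vee], the expected total area under $\mathbb P_g$ of the maximal cylinders of circumference at most $w$ is therefore at most $Cw^2$, with $C$ independent of $g$.

3. Weil–Petersson volumes satisfy [Mir13, MZ]
$$V_{g,n}(L)\le e^{\sum L_i/2}\,C^{2g+n}(2g+n)!,\qquad V_{g,0}\ge C^{-g}(2g)!.$$
Also $\mathbb P_{\rm WP}(\operatorname{sys}<\epsilon)=O(\epsilon^2)$.

4. For a log-concave law and a seminorm $N$, we have $\mathbb P(N>u\,\mathbb EN)\le Ce^{-cu}$ with absolute constants [Bor]. All our samples are log-concave.

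5. If the joint factorial moments of a vector of counts converge to $\prod\lambda_i^{r_i}$, then the counts converge to independent Poisson variables with means $\lambda_i$ [Bol, Theorem 1.23].

In Sections 5–7, constants may depend on the lower bound for the systole unless they are called absolute.

## 3. A comparison inequality

For symmetric random vectors, write $\xi\preceq\xi'$ if $\mathbb E\Phi(\xi)\le\mathbb E\Phi(\xi')$ for every bounded continuous $\Phi$ whose sublevel sets are convex and symmetric. By truncation, the inequality then holds for all even convex $\Phi$. The relation is preserved by linear maps and by limits in distribution. For tuples of random holomorphic functions, we require it for the values at each finite set of points.

Call a function on a finite-dimensional complex vector space *admissible* if it has the form
$$w\mapsto\int|\ell_y(w)|\,dm(y)+A(w),$$
where the $\ell_y$ are linear, $m$ is a positive measure and $A\ge0$ is a Hermitian form. The functions $V_t$ are admissible.

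**Lemma 3.1.** *Let $W\subseteq W'$. Let $V'$ be admissible on $W'$ with $e^{-V'}$ integrable, and suppose that $V-V'|_W$ is admissible on $W$. Then samples $w$ of $V$ and $w'$ of $V'$ satisfy $w\preceq w'$.*

*Proof.* By approximation, we may assume that the integrals are finite sums and that the Hermitian part $A'$ of $V'$ is definite. Since $e^{-\sqrt u}$ is completely monotone, there is a probability measure $\nu$ on $(0,\infty)$ with
$$e^{-|\zeta|}=\int e^{-m|\zeta|^2}\,\nu(dm).$$
Apply this to the terms $|\ell|$ of $V-V'|_W$, and condition on the resulting mixing variables. This reduces us to the case
$$V'=\sum_{i=1}^n|\ell_i|+A',\qquad V=\sum_{i=1}^n|\ell_i|+A,\qquad A\ge A'|_W .$$

Now $w$ is a mixture of centred Gaussians with precision $P_m=A+\sum m_i|\ell_i|^2$ on $W$. The vector $m$ has density proportional to $f(m)=1/\det P_m$ with respect to $\nu^{\otimes n}$. Given $m$, the variance of a linear functional $\ell$ is
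$$K_m(\ell)=\max_{w\in W\setminus0}|\ell(w)|^2/P_m(w).$$
Define $f'$ and $K'_m$ in the same way for $w'$. Then $K_m\le K'_m$, and $K'_m$ decreases in $m$. Moreover,
$$\partial_i\log f=-K_m(\ell_i),\qquad \partial_i\log f'=-K'_m(\ell_i).$$
Hence $f'$ is log-supermodular and $f/f'$ is increasing.

Let $\Psi(K)$ be the expectation of $\Phi$ under the centred Gaussian with covariance $K$. By Anderson's inequality [And], $\Psi$ is increasing. The FKG inequality [KR] says that increasing functions are positively correlated under a log-supermodular density. It gives the second inequality in
$$\mathbb E\Phi(w)=\mathbb E_f\Psi(K_m)\le\mathbb E_f\Psi(K'_m)\le\mathbb E_{f'}\Psi(K'_m)=\mathbb E\Phi(w').\qquad\square$$

**Lemma 3.2.** *Let $\xi\preceq\xi'$ have finite second moments. If the Hessian of $\Phi$ has norm at most $2$, then*
$$|\mathbb E\Phi(\xi')-\mathbb E\Phi(\xi)|\le\mathbb E|\xi'|^2-\mathbb E|\xi|^2 .$$
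*In particular, equal second moments imply equal laws.*

*Proof.* By symmetry we may replace $\Phi$ by its even part. Then $|\cdot|^2\pm\Phi$ are even and convex. $\square$

## 4. The random differential on the disc

Define $V_t$ on $\mathbb D$ by the same formula as on $X$.

**Proposition 4.1.** *For each $t\ge0$ there is a random holomorphic quadratic differential $q_t^{\mathbb D}$ on $\mathbb D$ with the following properties.*

*(i) Let $W_1,\dots,W_k$ be finite-dimensional spaces of differentials that are holomorphic near $\overline{\mathbb D}$. Let $w_j$ be independent samples of $V_t|_{W_j}$. Then $(w_1,\dots,w_k)$ is dominated, in the order $\preceq$, by $k$ independent copies of $q_t^{\mathbb D}$.*

*(ii) Its law is Möbius-invariant, and its supremum on each compact set has an exponential moment.*

*(iii) The constants $a(t)=\mathbb E|q_t^{\mathbb D}|_\sigma$ and $b(t)=\mathbb E|q_t^{\mathbb D}|_\sigma^2$ satisfy*
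$$a(t)+2t\,b(t)=\frac3{2\pi}.\tag{4.1}$$

*Proof.* First let $t>0$. Let $q^{(N)}$ be a sample of $V_t$ on the polynomials of degree less than $N$. By Lemma 3.1, these samples increase with $N$, and each is dominated by the corresponding Gaussian sample of $t\|\cdot\|_2^2$. The Bergman kernel then gives $\mathbb E|q^{(N)}|_\sigma^2\le3/(4\pi t)$ at every point. So the sequence is tight, and by Lemma 3.2 it converges in distribution. Call the limit $q_t^{\mathbb D}$. Fact 4 gives exponential moments on compact sets, uniformly in $N$.

For (i), replace a basis of each $W_j$ by its Taylor polynomials of degree less than $N$. Apply Lemma 3.1 to the direct sum and let $N\to\infty$.

A Möbius map $\phi$ preserves $V_t$. Hence (i) gives $\phi^*q^{(N)}\preceq q_t^{\mathbb D}$, and so $\phi^*q_t^{\mathbb D}\preceq q_t^{\mathbb D}$. The same holds for $\phi^{-1}$, and Lemma 3.2 gives (ii).

For (iii), put $U=q/|q|+2tq/\sigma$. Integration by parts in the constant coefficient of $q=q^{(N)}$ gives
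$$\int_{\mathbb D}\mathbb E\big[U(z)\overline{q(0)}\big]\,dx\,dy=2.\tag{4.2}$$
The integrand is bounded uniformly in $N$ and $z$. The function $q\mapsto U(z)\overline{q(0)}$ is continuous unless $q(z)=0$ and $q\not\equiv0$. For almost every $z$, this event has probability zero in the limit. So (4.2) holds for $q=q_t^{\mathbb D}$.

For this $q$, the function $w\mapsto\mathbb E[U(0)\overline{q(w)}]$ is antiholomorphic and rotation-invariant. It is therefore constant, equal to $4(a+2tb)$. Applying the Möbius map $\zeta\mapsto(\zeta+z)/(1+\bar z\zeta)$, we get
$$\mathbb E\big[U(z)\overline{q(0)}\big]=4(a+2tb)(1-|z|^2)^2 .$$
Since $\int_{\mathbb D}(1-|z|^2)^2\,dx\,dy=\pi/3$, equation (4.2) gives (4.1).

In particular, $\mathbb E|q^{(N)}|_\sigma\le3/2\pi$ for all $N$ and all $t>0$. For fixed $N$, this bound passes to $t=0$. By fact 4, the second moments at $t=0$ are then also bounded uniformly in $N$. With this bound, the whole argument applies to $t=0$. $\square$

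We put $q^{\mathbb D}=q_0^{\mathbb D}$.

## 5. Local convergence

In this section, $q$ is a sample of $V_t$ on $Q(X)$.

**Proposition 5.1 (Schwarz lemma).** *Let $\iota_1,\dots,\iota_k$ be conformal embeddings of a neighbourhood of $\overline{\mathbb D}$ into $X$, with disjoint images. Then $(\iota_1^*q,\dots,\iota_k^*q)$ is dominated by $k$ independent copies of $q_t^{\mathbb D}$.*

*Proof.* The space $Q(X)$ embeds in $\bigoplus_j\iota_j^*Q(X)$. By the classical Schwarz lemma, $\iota_j^*\sigma_X\le\sigma_{\mathbb D}$. Hence $V_t(q)-\sum_jV_t(\iota_j^*q)$ is admissible. Now apply Lemma 3.1 and Proposition 4.1(i). $\square$

With $\rho(x)=\tanh(\operatorname{inj}(x)/2)$, this gives
$$\mathbb E|q|_\sigma(x)\le a(t)\rho(x)^{-2},\qquad\mathbb E|q|_\sigma^2(x)\le b(t)\rho(x)^{-4}.\tag{5.1}$$
Put $r(x)=\min(1,\operatorname{inj}(x))$, and let $M(x)$ be the supremum of $|q|_\sigma$ on $B(x,r(x)/2)$. We also get
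$$\mathbb P(M(x)>u)\le Ce^{-cu},\tag{5.2}$$
with constants that depend only on a lower bound for $r(x)$.

**Proposition 5.2.** *Let $X_g$ be tame. There are sets $G_g\subseteq X_g$ whose complements have area $o(g)$, on which the injectivity radius tends to infinity uniformly, with the following property. If $x_1,\dots,x_k\in G_g$ have mutual distances tending to infinity, then $(q^{x_1},\dots,q^{x_k})$ converges in distribution to $k$ independent copies of $q_t^{\mathbb D}$.*

*Proof.* Integration by parts along the radial vector field of $Q(X)$ gives
$$\mathbb E\big(\|q\|_1+2t\|q\|_2^2\big)=6g-6=\frac3{2\pi}\operatorname{Area}(X).$$
Put $\alpha=\mathbb E|q|_\sigma-a(t)$ and $\beta=\mathbb E|q|_\sigma^2-b(t)$. By (4.1), we have $\int_X(\alpha+2t\beta)\,\sigma=0$. By (5.1) and tameness, the positive parts of $\alpha$ and $\beta$ have integral $o(g)$. Therefore
$$\int_X(|\alpha|+t|\beta|)\,\sigma=o(g).\tag{5.3}$$
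Let $G_g$ be the set of $x$ with $\operatorname{inj}(x)>R_g$ and $\int_{B(x,R_g)}|\alpha|\,\sigma\le1/R_g$. If $R_g\to\infty$ slowly enough, then its complement has area $o(g)$, by Fubini's theorem.

By Proposition 5.1, the tuples $(q^{x_j})_j$ are tight, with uniformly bounded exponential moments on compact sets. Each subsequential limit $(p_j)_j$ is dominated by independent copies of $q_t^{\mathbb D}$. By the definition of $G_g$, it satisfies $\mathbb E|p_j|_\sigma=a(t)$ everywhere.

Thus $|p_j(z)|$ is stochastically dominated by $|q_t^{\mathbb D}(z)|$ and has the same mean. So the two have the same law, and hence the same second moment. Lemma 3.2 now identifies the joint law of the $p_j$. $\square$

*Proof of Theorem 1.4(a).* Compare $Z_t$ with the Gaussian integral, using Jensen's inequality and $\|q\|_1^2\le\operatorname{Area}(X)\|q\|_2^2$. For every $X$ and $t>0$, this gives
$$\log Z_t=d\log(\pi/t)+O(g\,t^{-1/2}),$$
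with an absolute constant. Writing $\mathbb E_\tau$ for expectation at parameter $\tau$, we also have
$$\log Z_0=\log Z_t+\int_0^t\mathbb E_\tau\|q\|_2^2\,d\tau .$$
The integrand is $O(g)$ uniformly in $\tau$, by Lemma 3.1 and (5.1). For $\tau>0$ it equals $(4\pi b(\tau)+o(1))g$, by (5.3). Let $g\to\infty$ and then $t\to\infty$. It follows that $g^{-1}\log Z_0$ has a limit that does not depend on the tame sequence. Finally, $Z_0$ is $(6g-6)!$ times the volume of the unit ball. $\square$

The same formulas with $t=1$ show that
$$Z_0(X)\ge e^{-Cg}\ \text{ for all }X,\qquad Z_0(X)\le e^{C_\epsilon g}\ \text{ if }\operatorname{sys}(X)\ge\epsilon.\tag{5.4}$$

From now on, $t=0$.

## 6. Jets and the flat metric

Let $X=X_g$ belong to a tame sequence. Suppose that a linear map $J\colon Q(X)\to\mathbb C^m$ has a linear right inverse $S$. By translation in $Q(X)$, the density $f$ of $Jq$ satisfies
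$$|\log f(u)-\log f(u')|\le\|S(u-u')\|_1.\tag{6.1}$$

**Lemma 6.1.** *Fix $k$ and let $g$ be large. If $x_1,\dots,x_k$ have mutual distances at least $\eta\in(0,1]$, then $(j_{x_1}q,\dots,j_{x_k}q)$ has a density satisfying*
$$f_{\mathbf x}(u)\le C\eta^{-C}e^{-c|u|}.$$
*For a single point of $G_g$, the constants are absolute. For points as in Proposition 5.2, $f_{\mathbf x}$ converges locally uniformly to $\prod_jf_*(u_j)$, where $f_*$ is the positive continuous density of $j_0q^{\mathbb D}$.*

*Proof.* We first construct a right inverse of the jet map.

Choose $R$, independent of $g$, so that every ball of radius $R$ has area at least $12\pi k$. With $B_j=B(x_j,R)$, solve
$$\Delta\psi_j=12\pi\big(\delta_{x_j}-\mathbf 1_{B_j}/\operatorname{Area}(B_j)\big).$$
After a cut-off logarithm is subtracted from $\psi_j$, the right side is bounded, has mean zero and is supported in $B_j$. The Poincaré inequality on $B(x_j,R+1)$ and interior estimates bound the oscillation of the remainder on $\overline{B_j}$. The maximum principle bounds it elsewhere. So we may normalize
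$$\psi_j=6\log\min(1,\operatorname{dist}(\cdot,x_j))+O(1).$$
The weight $\psi=\sum\psi_j$ satisfies $\Delta(\log\sigma+\psi)\ge1$.

Given jets $u$, let $v$ be a smooth differential made from the corresponding polynomials, cut off at distance comparable to $\eta$ from the $x_j$. Hörmander's $L^2$ theorem [Dem, Chapter VIII] gives $v'$ with $\bar\partial v'=\bar\partial v$ and
$$\int|v'|_\sigma^2e^{-\psi}\sigma\le C\int|\bar\partial v|_\sigma^2e^{-\psi}\sigma\le C\eta^{-C}|u|^2.$$
This forces $v'$ to vanish to order $3$ at each $x_j$. Thus $v-v'\in Q(X)$ has jets $u$ and $L^2$ norm at most $C\eta^{-C}|u|$.

It follows that the Gram matrix of the $3k$ Poincaré series that represent the jets has inverse of norm at most $C\eta^{-C}$. These series are bounded in $L^1$. So their span contains a right inverse with $\|Su\|_1\le C\eta^{-C}|u|$. At a single point of $G_g$, the series $\Theta(z^jdz^2)$ for $j\le2$ give this directly, with an absolute constant.

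By (6.1), $f_{\mathbf x}(u)$ is at most a constant times its average over a ball of radius $c\eta^{C}$ about $u$. The stated bound follows from (5.2). For $\eta=1$, the functions $\log f_{\mathbf x}$ are uniformly Lipschitz, so convergence in distribution implies locally uniform convergence. $\square$

We record two consequences.

First, the Kac–Rice formula applies. Let $F\ge0$ be supported on $\eta$-separated tuples. Then
$$\mathbb E\sum_{p_1,\dots,p_k\text{ zeros}}F(\mathbf p,j_{\mathbf p}q)=\int_{X^k}\int_{\mathbb C^{2k}}F(\mathbf x,u)\,f_{\mathbf x}(u)\prod_{j}\frac{|u_{j,1}|^2}{4}\,du\,\sigma^{\otimes k},\tag{6.2}$$
where $u_j=(0,u_{j,1},u_{j,2})$, and the factor $4$ is $\sigma(0)$. In particular, the expected number of zeros outside $G_g$ is $o(g)$.

Second, let $n(x)$ be the number of zeros in $B(x,r(x)/8)$. Jensen's formula gives $n(x)\le C+C\log(M(x)/|q|_\sigma(x))$. Hence
$$\mathbb E\,n(x)^2\le C,\tag{6.3}$$
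with an absolute constant on $G_g$.

**Proposition 6.2.** *The flat metric of $q^{\mathbb D}$ is almost surely complete. For each $R$, all but $o(g)$ zeros of $q$, in expectation, have the following property: the flat ball of radius $R$ about a lift of the zero projects injectively from the universal cover to $X$.*

*Proof.* For $x\in G_g$, let $D_\rho$ be the flat distance for $q^x$ from $B(0,1)$ to the complement of $B(0,\rho)$. We claim that
$$\lim_{\rho\to\infty}\ \limsup_{g\to\infty}\ \sup_{x\in G_g}\mathbb P(D_\rho\le R)=0.\tag{6.4}$$
Completeness then follows from Proposition 5.2. For the second assertion, cover $G_g$ by $O(g)$ balls of radius $1/8$ centred in $G_g$, and use (6.3), (6.4) and the Cauchy–Schwarz inequality.

To prove (6.4), fix a maximal $1/10$-separated net in the hyperbolic plane and a large absolute constant $s$. Fix $n$, and let $\rho$ be large in terms of $n$. Suppose that a path of flat length at most $2R$ leads from $B(0,1)$ out of $B(0,\rho)$.

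Let $y_1$ be a net point closest to the start of the path. Let $y_{i+1}$ be a net point closest to the last exit of the path from $B(y_i,s+1)$. Then $y_1,\dots,y_n$ are $s$-separated, and consecutive points are within $s+2$ of each other. There are at most $C^n$ such chains.

The path crosses each annulus $B(y_i,1/4)\setminus B(y_i,1/10)$, and at least $n/2$ of the crossings have flat length at most $4R/n$. On such a crossing, $|q|_\sigma\le C(R/n)^2$ on a set whose distances from $y_i$ have measure at least $1/10$. By the Beurling–Nevanlinna projection theorem [GM], this set has harmonic measure at least an absolute $\theta>0$ in $B(y_i,1/2)$. The two-constants theorem gives
$$|q|_\sigma(y_i)\le C_R\,n^{-2\theta}(1+M(y_i)).$$
So there are $m=\lceil n/4\rceil$ indices that all satisfy $M(y_i)>n^\theta$, or that all satisfy $|q|_\sigma(y_i)\le C_Rn^{-\theta}$.

Fix the chain and the indices, and let $g$ be large. By Proposition 5.1, $\mathbb E\exp(c\sum M(y_i))\le C^m$. So the first event has probability at most $(Ce^{-cn^\theta})^m$.

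For the second event, take the Poincaré series of the Möbius images of $dz^2$ centred at the $y_i$. Their norms at $y_j$ tend to $\frac14\cosh^{-4}(\operatorname{dist}(y_i,y_j)/2)$. For large $s$, the matrix of their values is uniformly diagonally dominant. Hence evaluation at the $y_i$ has a right inverse with $\|Su\|_1\le C\sum|u_i|$. By (6.1), the joint density of the values is at most $C^m$. So the second event has probability at most $(C_Rn^{-2\theta})^m$.

The sum of these bounds over all chains and index sets tends to $0$ as $n\to\infty$. $\square$

Propositions 4.1, 5.2 and 6.2 prove Theorem 1.3 for tame sequences.

## 7. The length spectrum on a fixed surface

Let $L>0$ be small, and put $\Lambda=\log(1/L)$. Call a zero $p$ with jet $(0,q_1,q_2)$ *regular* if
$$|q|_\sigma\le\Lambda^2\ \text{ on }B(p,r(p)/8),\qquad|q_1|\le L^{1/2}\Lambda^2,\qquad|q_2|\ge\Lambda^{-5}.\tag{7.1}$$
Call $p$ *exceptional* if it is not regular and is an endpoint of a saddle connection of length at most $L$. Put
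$$h(p)=\pm\frac{\pi i}8\,q_1^2\,q_2^{-3/2}.$$

**Lemma 7.1.** *Let $L$ be small.*

*(a) If $p$ satisfies the first condition in (7.1) and is an endpoint of a saddle connection of length at most $L$, then it satisfies the second condition.*

*(b) A regular zero $p$ has exactly one other zero $p'$ within distance $\Lambda^{-8}$. They are joined by a saddle connection with holonomy $(1+o(1))h(p)$ as $L\to0$. Every other saddle connection at $p$ is longer than $L$.*

*Proof.* Cauchy's estimates give $q^p(z)=z(q_1+q_2z+O(\Lambda^2z^2))$ near $0$, with $q_2=O(\Lambda^2)$.

For (a), we have $|q^p(z)|\ge|q_1z|/2$ when $|z|\le c|q_1|\Lambda^{-2}$. A saddle connection at $p$ must leave this disc, so its length is at least $c|q_1|^2\Lambda^{-3}$.

For (b), Rouché's theorem gives exactly one further zero $z'=-(1+o(1))q_1/q_2$ in $|z|\le\Lambda^{-8}$. On this disc,
$$q^p(z)=(1+o(1))\,q_2\,z(z-z').$$
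A path from $p$ that leaves the disc has flat length at least $c\Lambda^{-19}$. This is much more than $L$ and than $|h(p)|$. Inside the disc, flat geodesics are determined by their endpoints, so there is exactly one saddle connection. Its holonomy is $\pm\int_0^{z'}\sqrt{q^p}\,dz$. The formula follows from $\int_0^1\sqrt{u(1-u)}\,du=\pi/8$. $\square$

Define the universal constant
$$\kappa=\frac8\pi\int_{\mathbb C}f_*(0,0,w)\,|w|^3\,dw\in(0,\infty).$$

**Proposition 7.2.** *Let $\Omega=-\Omega$ be a subset of the closed unit disc whose boundary has measure zero. As $g\to\infty$ and $L\to0$, the expected number of exceptional zeros is $o(gL^2)$. The expected number of regular zeros with $h(p)\in L\Omega$ is*
$$\Big(\frac{\kappa|\Omega|}\pi+o(1)\Big)L^2\operatorname{Area}(X).$$
*The same holds with $h(p)$ replaced by the holonomy in Lemma 7.1(b). If $g\to\infty$ first, the error terms do not depend on the tame sequence.*

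*Proof.* Cover $X$ by $O(g)$ balls $B(x,r(x)/8)$. By (5.2), (6.3) and the Cauchy–Schwarz inequality, the expected number of zeros violating the first condition in (7.1) is $O(ge^{-c\Lambda^2})=o(gL^2)$.

By Lemma 7.1(a), all other exceptional zeros have $|q_1|\le L^{1/2}\Lambda^2$ and $|q_2|<\Lambda^{-5}$. By (6.2), their expected number is $O(gL^2\Lambda^{-2})$.

For fixed $q_2$, the map $q_1\mapsto h$ is two-to-one, and a change of variables gives
$$\int_{h\in L\Omega}\frac{|q_1|^2}4\,dq_1=\frac8{\pi^2}L^2|\Omega|\,|q_2|^3.\tag{7.2}$$
The main term now follows from (6.2), Lemma 6.1 and dominated convergence. Applying it to neighbourhoods of $\partial\Omega$ allows us to replace $h(p)$ by the holonomy.

For fixed $L$, the zeros outside $G_g$ contribute $o(g)$. On $G_g$, all the constants used are absolute. This gives the last assertion. $\square$

**Proposition 7.3.** *Theorem 1.2 holds with means $12\pi\kappa(b_i^2-a_i^2)$.*

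*Proof.* Fix disjoint intervals $[\alpha_i,\beta_i]$. Put $L=2g^{-1/2}\max_i\beta_i$ and $\eta=\Lambda^{-8}$. By Proposition 7.2, with probability tending to $1$ there are no exceptional zeros.

For each pair $\{p,p'\}$ as in Lemma 7.1(b), select one of the two points by an independent fair coin. Let $Y_i$ count the selected regular zeros with $\sqrt g\,|h(p)|\in[\alpha_i,\beta_i]$. By Lemma 7.1 and Proposition 7.2, with probability tending to $1$, $Y_i$ is the number of saddle connections with length in $g^{-1/2}[\alpha_i,\beta_i]$.

Distinct selected regular zeros are $\eta$-separated. Each $\eta$-separated $K$-tuple of regular zeros is selected with probability $2^{-K}$. So a joint factorial moment of orders $r_i$, with $K=\sum r_i$, is $2^{-K}$ times the expected number of $\eta$-separated $K$-tuples of regular zeros with the prescribed ranges for $|h|$.

Dropping the first condition in (7.1) changes this expectation by $O(g^{K+1}e^{-c\Lambda^2})=o(1)$. We can then use (6.2) and (7.2). We split $X^K$ into three parts.

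- Tuples with two points at distance less than $1$ have volume $O(g^{K-1})$. They contribute $O(g^{K-1}\eta^{-C}L^{2K})=o(1)$.
- Of the other tuples, those with a point outside $G_g$, or with two points within $\log\log g$ of each other, have volume $o(g^K)$. They contribute $o(g^KL^{2K})=o(1)$.
- On the remaining tuples, Lemma 6.1 gives dominated convergence of the densities to the product density.

Hence the factorial moment tends to $\prod_i\big(2\pi\kappa(\beta_i^2-\alpha_i^2)\big)^{r_i}$, and the $Y_i$ converge to independent Poisson variables.

Rescaling $q$ to area $1$ divides lengths by $\|q\|_1^{1/2}$, whose ratio to $\sqrt{6g}$ tends to $1$ in probability. Take $\alpha_i=\sqrt6\,a_i$ and $\beta_i=\sqrt6\,b_i$. The result follows, since the limiting intensity has no atoms. $\square$

## 8. From a fixed surface to the whole moduli space

**Proposition 8.1.** *For small $\epsilon$, we have $\mathbb P_{\rm MV}(\operatorname{sys}<\epsilon)\le C\epsilon\log(1/\epsilon)$, with an absolute constant.*

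*Proof.* Suppose that $X$ has a closed geodesic of length $\ell<\epsilon$. Its annular cover is $\{|\operatorname{Im}\zeta|<H+1\}/\mathbb Z$, where $H+1=\pi/2\ell$. By the collar lemma, the part $|\operatorname{Im}\zeta|\le H$ embeds in $X$. On its boundary, $\sigma$ is comparable to $1$ and the injectivity radius is bounded below.

Write $q=\sum a_ne^{2\pi in\zeta}d\zeta^2$. By (5.2), with probability at least $9/10$ we have $|q|\le C$ on both boundary circles. In that case $|a_0|\le C$, and $|q-a_0|\le Ce^{-\pi H}$ for $|\operatorname{Im}\zeta|\le H/2$.

Let $\varphi\in Q(X)$ be the push-forward of $d\zeta^2$ from the annular cover. Then $\|\varphi\|_1\le\pi/\ell$. On the embedded annulus, $\varphi-d\zeta^2$ has $L^1$ norm at most $2$, so $|a_0(\varphi)|\ge1/2$. By (6.1), the density of $a_0$ is at most $C\ell^{-2}$. Hence $|a_0|\ge c\ell$ with probability at least $9/10$.

When both events occur, the natural coordinate of $q$ on $|\operatorname{Im}\zeta|\le H/2$ has derivative $\sqrt{a_0}\,(1+O(e^{-\pi H}/\ell))$. So $q$ has a cylinder whose circumference $w$ satisfies $c\ell\le w^2\le C$ and whose area is at least $cw^2/\ell$. Consequently, the sum over maximal cylinders
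$$\sum_{w^2\le C}\text{area}\cdot\min(1,\epsilon/w^2)$$
has conditional expectation at least $c$, given $X$. By fact 2, its expectation under $\mathbb P_g$ is $O(\epsilon\log(1/\epsilon))$. $\square$

**Proposition 8.2.** *For each $\epsilon>0$ there are sets $T_g(\epsilon)\subseteq\{\operatorname{sys}\ge\epsilon\}$ such that every sequence $X_g\in T_g(\epsilon)$ is tame, and $\{\operatorname{sys}\ge\epsilon\}\setminus T_g(\epsilon)$ has measure tending to $0$ for both $\mathbb P_{\rm MV}$ and $\mathbb P_{\rm WP}$.*

*Proof.* Fix $R,\theta>0$. Let $E$ be the set of surfaces with $\operatorname{sys}\ge\epsilon$ and $\operatorname{Area}\{\operatorname{inj}<R\}\ge\theta g$. By (5.4), $\mathbb P_{\rm MV}(E)\le e^{Cg}\mathbb P_{\rm WP}(E)$. By a diagonal argument, it therefore suffices to show that $\mathbb P_{\rm WP}(E)\le C^gg^{-cg}$.

On a surface in $E$, each point with $\operatorname{inj}<R$ is within bounded distance of a simple closed geodesic of length at most $2R$. So the surface has $n=\lceil cg\rceil$ disjoint such geodesics. We count them with Mirzakhani's integration formula [Mir07].

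Suppose that cutting along them gives $k$ pieces, of genera $g_v$ and with $n_v$ boundary curves. Then $\sum n_v=2n$ and $\sum g_v=g-n+k-1$. The type of an ordered, oriented multicurve is determined by the genera and by the partition of its $2n$ sides. Fact 3 gives
$$\mathbb P_{\rm WP}(E)\le\frac{C^g}{n!\,(2g)!}\sum_{k,(g_v),(n_v)}\frac{(2n)!}{k!}\prod_v\frac{(2g_v+n_v)!}{n_v!}.$$
The sum has at most $C^g$ terms.

Let $k_+$ be the number of pieces of positive genus, and put $k_0=k-k_+$. The product over $v$ is at most $C^g(2\sum g_v-2k_+)!$. For $0\le m\le6g$ we have $m!=g^me^{O(g)}$. Hence each term, including the prefactor, is at most $C^gg^{-n+k_0-k_+}$. A planar piece has at least three boundary curves, so $k_0\le2n/3$. Thus $\mathbb P_{\rm WP}(E)\le C^gg^{-n/3}$. $\square$

A limit that holds along all tame sequences holds uniformly on $T_g(\epsilon)$. Condition on $X$, let $g\to\infty$, and then let $\epsilon\to0$ using Proposition 8.1. This completes the proof of Theorem 1.3. It also proves Theorem 1.1 with means $12\pi\kappa(b_i^2-a_i^2)$.

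*Proof of Theorem 1.4(b).* On $T=T_g(\epsilon)$ we have $Z_0=e^{(c_*+o(1))g}$ uniformly. For small $\epsilon$ and large $g$, both measures of $T$ are close to $1$. Hence
$$\mathbb E_{\rm WP}Z_0=\frac{\mathbb E_{\rm WP}[Z_0\mathbf 1_T]}{\mathbb P_{\rm MV}(T)}=e^{(c_*+o(1))g}.$$
So the density $Z_0/\mathbb E_{\rm WP}Z_0$ is $e^{o(g)}$ on $T$. Now let $\epsilon$ tend to $0$ slowly with $g$. $\square$

## 9. Grafting and the value of the constant

It remains to show that $\kappa=3/2$. Let $q$ have law $\mathbb P_g$. Almost surely, its zeros are simple and it has no horizontal saddle connection.

The three horizontal prongs at a zero $p$ bound three *sectors* of angle $\pi$. The prong that does not bound a given sector is called *opposite* to it. Let $f$ be chosen uniformly among the $12g-12$ sectors of $q$.

Use flat coordinates in which $p$ is the origin and $f$ is the upper half-plane. For $s>0$, let $R_s(f)=[-s,s]\times[0,y_s]$ be the highest immersed rectangle on this base with no zero in its interior. Almost surely, its boundary contains exactly one zero besides the one at the origin. This is a point $p'=(x_s,y_s)$ on the top side. Let $\gamma$ be the saddle connection from $p$ to $p'$ inside the rectangle. Since $\mathbb P_g$ is invariant under the Teichmüller flow, the law of $(x_s/s,sy_s)$ does not depend on $s$.

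Suppose that two such rectangles pass through a given point with the same upward direction. Their base zeros then differ by at least $s$ in the horizontal coordinate, since otherwise the higher one would lie inside the other rectangle. So at most three rectangles do so. It follows that $\sum_f2sy_s(f)\le6\|q\|_1$, and hence
$$\mathbb E\,y_s\le2/s.\tag{9.1}$$
For the same reason, $\gamma$ ends in a given sector for at most three choices of $f$.

We now describe the surgery. Fix $\delta>0$. At each end of $\gamma$, take the segment of length $\delta$ on the prong opposite to the sector containing $\gamma$. We call these two segments *slits*. Suppose that the union of $R_s(f)$ and the slits is embedded.

Cut along $\gamma$ and the slits. Insert the parallelogram spanned by $(2\delta,0)$ and $(x_s,y_s)$. Glue its slanted sides to the two copies of $\gamma$. Glue the two halves of each horizontal side to the two copies of the adjacent slit.

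The copies of $p$ and $p'$ become regular points, and the tips of the slits become simple zeros. We mark the new sector that contains the bottom of the parallelogram. We call this operation *grafting*.

**Lemma 9.1.** *Up to null sets, grafting is a bijection onto the set of pairs $(q,f)$ for which $R_{s+\delta}(f)$ is embedded and $|x_{s+\delta}|<s$. It preserves $\mu$ and increases the area by $2\delta y_s$. The new value of $(x_{s+\delta},y_{s+\delta})$ is the old value of $(x_s,y_s)$.*

*Proof.* The parts of $R_s(f)$ on the two sides of $\gamma$, together with the parallelogram, form the new rectangle $R_{s+\delta}$.

Conversely, suppose that $R_{s+\delta}$ is embedded and $|x_{s+\delta}|<s$. Then it contains the parallelogram $\gamma+[-\delta,\delta]$. Remove this parallelogram, glue the slanted sides together, and fold each horizontal side at its midpoint. This is the inverse operation.

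Period coordinates are integrals of $\sqrt q$ over closed curves in the orientation double cover. These curves can be chosen to avoid the slits and to cross $\gamma$ transversally. Each crossing changes the period by $\pm2\delta$. So grafting is locally a translation in period coordinates. $\square$

The flat universal cover is CAT(0). In it, the rectangle is convex, and $\gamma$ together with the slits is a geodesic. So their union is embedded in the universal cover. By (9.1) and Propositions 6.2, 8.1 and 8.2, all the embeddedness conditions above therefore hold in $X$ with probability tending to $1$.

**Proposition 9.2.** *As $g\to\infty$, the pair $(x_s/s,\,2sy_s)$ converges in distribution to a uniform variable on $[-1,1]$ and an independent exponential variable of mean $1$.*

*Proof.* We may take $s=1$. The laws are tight by (9.1).

We first show that the horizontal position is uniform. Fix $\delta,\eta\in(0,1)$ and $T\ge1$, and suppose that $x_1<1-\delta$. One prong at $p'$ runs to the right along the top of $R_1(f)$. Let $f'$ be the sector opposite to this prong. The map $f\mapsto f'$ is at most three-to-one. So outside a set of probability $2/T+6/(T\eta)+o(1)$, the following hold:

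- $y_1(f)\le T$;
- $y_T(f')\le\eta$;
- the flat ball of radius $10T$ about a lift of $p$ projects injectively.

In this case, graft at $f'$, using the rectangle $R_T(f')$ and the parameter $\delta$. The slit at $p'$ lies on the top side of $R_1(f)$. The rest of the cut is a geodesic that leaves $R_1(f)$ at $p'$, and by convexity it does not return. Thus $R_1(f)$ survives the surgery, and the zero on its top side moves to $(x_1+\delta,y_1)$.

The resulting map on pairs $(q,f)$ is injective. Indeed, the grafted sector is recovered from the new pair by the rule that defined $f'$, and Lemma 9.1 then undoes the surgery. The map preserves $\mu$ and increases the area by at most $2\eta$. So for each Borel set $E\subseteq(-1,1-\delta)\times(0,\infty)$,
$$\mathbb P\big((x_1,y_1)\in E+(\delta,0)\big)\ge e^{-2\eta}\Big(\mathbb P\big((x_1,y_1)\in E\big)-\frac2T-\frac6{T\eta}-o(1)\Big).$$
The mirror construction gives the same inequality for shifts to the left. Let $g\to\infty$, then $T\to\infty$, and then $\eta\to0$. The probabilities of $E$ and of $E+(\delta,0)$ differ by $o(1)$, uniformly in $E$. Hence every subsequential limit law is the product of the uniform law on $[-1,1]$ and some law $\nu$ on $[0,\infty)$.

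To find $\nu$, graft at $f$ itself and put $\tau=1+\delta$. For continuous compactly supported $F$, Lemma 9.1 gives
$$\mathbb E\big[F(y_\tau)\mathbf 1_{|x_\tau|<1}\big]=\mathbb E\big[F(y_1)e^{-2\delta y_1}\big]+o(1).$$
The pair $(x_\tau,y_\tau)$ has the law of $(\tau x_1,y_1/\tau)$. In the limit, we get
$$\frac1\tau\int F(y/\tau)\,d\nu(y)=\int F(y)\,e^{-2(\tau-1)y}\,d\nu(y).$$
So the measure $m=e^{2y}\nu$ satisfies $m(\tau J)=\tau\,m(J)$ for all $\tau>1$ and all bounded intervals $J$. It is therefore a multiple of Lebesgue measure, and $\nu=2e^{-2y}dy$. $\square$

We have $y_s\le s$ exactly when a saddle connection with holonomy in $[-s,s]^2$ starts in $f$. By Proposition 9.2, the probability of this event tends to $1-e^{-2s^2}$.

We compute the same probability from Proposition 7.2, with $L=\sqrt2\,s$ and with $\Omega$ a square of area $2$. A regular zero accounts for at most one sector, and an exceptional zero for at most three. So on $T_g(\epsilon)$, after letting $g\to\infty$, the conditional probability is
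$$\frac{4\kappa s^2}{\pi}\cdot\frac{4\pi(g-1)}{12(g-1)}+o(s^2)=\frac{4\kappa}3s^2+o(s^2).$$
The error term does not depend on $\epsilon$. Let $\epsilon\to0$ and then $s\to0$. We obtain $4\kappa/3=2$, so $12\pi\kappa=18\pi$. This completes the proofs of Theorems 1.1 and 1.2. $\square$
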